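\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amsfonts,amssymb,amsmath,mathrsfs,cite}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newenvironment{Corollary}{\par\noindent{\bf Corollary. }\it}{\par\bigskip}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\diag}{diag}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}

\title{Schrödinger operators on the half-line with compact resolvent and empty spectrum. The order of growth in completeness theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Schrödinger operator on the half-line with the Dirichlet condition whose resolvent is compact and whose spectrum is empty, so that its Weyl function is entire. It is obtained by adding a bounded complex potential to $-d^2/dx^2+\log(1+x)$. No real potential growing faster than the logarithm admits such a perturbation. For each small $\alpha>0$ we also obtain empty spectrum with $\re q\ge x^\alpha/2$ and $|\arg q|\le C\alpha$. Thus the Keldysh--Lidskii angle, which guarantees completeness of the root functions, cannot be enlarged by more than a constant factor even if only one eigenvalue is required.
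\end{abstract}

\section{Introduction and main results}

Let $q$ be a continuous complex-valued function on $\RR_+=[0,+\infty)$. We study the operator
$$
L_qy=-y''+q(x)y
$$
in $L_2(\RR_+)$. Its domain consists of all $y\in L_2(\RR_+)$ such that $y,y'\in AC_{loc}(\RR_+)$, $-y''+qy\in L_2(\RR_+)$ and $y(0)=0$.

If $q$ is real and tends to $+\infty$, the resolvent is compact, and this alone gives a basis of eigenfunctions. For complex $q$ there are three separate questions: {\it discreteness of the spectrum, completeness of the root functions,} and {\it existence of eigenvalues}.

Conditions for discreteness go back to Naimark \cite{Naimark} and Lidskii \cite{Lidskii}. We shall use the result of Tumanov \cite[Lemma 1, Theorems 1, 2]{Tumanov}. Suppose that for large $x$ the potential is locally absolutely continuous, omits $(-\infty,0]$, and
\begin{equation}
\label{eqTum}
\re\sqrt{q}-\frac14\Bigl|\frac{q'}{q}\Bigr|\to+\infty,\quad x\to+\infty.
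\end{equation}
Then the resolvent of $L_q$ is compact. The square-integrable solutions of
\begin{equation}
\label{eqMain}
-y''+q(x)y=\lambda y
\end{equation}
are the multiples of one non-trivial solution $\eta(x,\lambda)$, with $\eta$ and $\eta'$ entire in $\lambda$, and the spectrum is the zero set of $\eta(0,\lambda)$. In other words, the spectrum is the set of poles of the {\it Weyl function} $\eta'(0,\lambda)/\eta(0,\lambda)$.

Completeness theorems relate the argument of $q$ to its growth. The method of Keldysh and Lidskii (see \cite{Lidskii,GK,AH,SS}) gives completeness if, for some $0<\alpha<2$,
\begin{equation}
\label{eqKL}
\liminf_{x\to+\infty}x^{-\alpha}\re q(x)>0,\qquad \sup_{x\ge0}|\arg q(x)|<\frac{\pi\alpha}{2+\alpha}.
\end{equation}
For the particular potentials $cx^\alpha$ completeness persists beyond the angle given by this method. This was shown by Savchuk and Shkalikov \cite{SS} for $\alpha=1$ and by Tumanov \cite{Tumanov2} for $0<\alpha<2$. One may therefore ask whether a restriction like \eqref{eqKL} is needed for Schrödinger operators at all.

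Without such a restriction even the existence of one eigenvalue is in question, see the discussion by Almog and Helffer \cite{AH}. On the whole line the spectrum can be empty. The standard example is $-d^2/dx^2+ix$ \cite{Herbst}, and the reason is that translations shift its spectrum. A boundary condition destroys this argument: on the half-line the same expression has a complete system of eigenfunctions. Perturbations that remove the whole spectrum are also known in abstract operator theory, e.g. \cite{BY}, but they are not multiplication operators. We know of no earlier example of an operator $L_q$ on the half-line with empty spectrum.

We show that such operators exist, and that they can be close to self-adjoint ones.

\begin{Theorem}
\label{thLog}
There is a complex-valued real-analytic potential $q$ on $\RR_+$, with $q'$ and $q''$ bounded, such that
$$
q(x)=\log x+Q(x)+o(1),\quad x\to+\infty,
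$$
where $Q$ is a smooth periodic function, the resolvent of $L_q$ is compact, and the spectrum of $L_q$ is empty. The Weyl function of $L_q$ is entire.
\end{Theorem}

\begin{Corollary}
Every finite subset of $\CC$ is the spectrum of an operator $L_q$ for which $q(x)-\log(1+x)$ is bounded.
\end{Corollary}

The same construction works for potentials of power growth.

\begin{Theorem}
\label{thPower}
There are absolute constants $\alpha_0,C_0>0$ with the following property. For each $\alpha\in(0,\alpha_0]$ there is a complex-valued real-analytic potential $q$ such that
$$
\re q(x)\ge x^\alpha/2,\quad |\arg q(x)|\le C_0\alpha\quad(x\ge0),\qquad
\limsup_{x\to+\infty}|x^{-\alpha}q(x)-1|\le C_0\alpha,
$$
the resolvent of $L_q$ is compact, and the spectrum of $L_q$ is empty.
\end{Theorem}

The potentials in both Theorems satisfy \eqref{eqTum}. By Theorem \ref{thPower}, the angle in \eqref{eqKL} has the correct order as $\alpha\to0$. Below it the root functions are always complete, and at a fixed multiple of it there may be none.

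The logarithm in Theorem \ref{thLog} is also the correct order of growth. This follows from the next statement, which is Keldysh's argument applied to the semigroup.

\begin{Theorem}
\label{thPos}
Let $|\im q|\le M$ and $\liminf_{x\to+\infty}\re q(x)/\log x>2M/\pi$. Then the resolvent of $L_q$ is compact and its root functions are complete in $L_2(\RR_+)$.
\end{Theorem}

Indeed, let $q$ be the potential of Theorem \ref{thLog}. For each $M>0$, a suitable dilation $\varepsilon^2q(\varepsilon x)$ has imaginary part bounded by $M$ and real part $c_0M\log(1+x)+O(1)$, with an absolute $c_0>0$, and the spectrum is still empty. We do not determine the best values of $c_0$ and $C_0$.

Our potentials are found from an inverse problem. We write down an entire candidate for the Weyl function, modelled on Mittag-Leffler's functions that are bounded outside a sector or a half-strip. The potential is recovered from the Gelfand--Levitan equation, which Marchenko extended to complex data \cite{Marchenko}. This equation says nothing about $q$ at infinity, so it does not show that the candidate is the true Weyl function. That is the main part of the proof.

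Here we use the steepest descent method of Deift and Zhou \cite{DZ}, in the form developed for orthogonal polynomials \cite{DKMVZ,Deift}. We were guided by the polynomials orthogonal with the weight $e^{iz^3}$, whose zeros move off to infinity \cite{DHK}. In our problem the phase function lives on an elliptic curve, and $Q$ is a complex Lamé potential.

The phase function, the potential and the elliptic model are constructed in the section ``Auxiliary results''. They are put together in the section ``Proofs of the Theorems''.

\section{Auxiliary results}

We fix $\rho\in[40,+\infty]$. The value $\rho=\infty$ corresponds to Theorem \ref{thLog}, and finite values to Theorem \ref{thPower}. Put
$$
\alpha=\frac{2}{2\rho-1},\qquad \nu=1+\frac\alpha2,\qquad \omega(\zeta)=\rho\log\Bigl(1+\frac\zeta\rho\Bigr),\qquad \zeta_s=(\zeta+\rho)e^{s/\rho}-\rho .
$$
For $\rho=\infty$ all formulas are understood as limits: $\alpha=0$, $\omega=\zeta$, $\zeta_s=\zeta+s$. In all cases $\omega(\zeta_s)=\omega(\zeta)+s$. Roots, logarithms and arguments are principal unless another branch is specified.

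For $a>0$ and $b=re^{i\theta}$, $\pi/2\le\theta\le3\pi/4$, consider
$$
P(\zeta)=\int_0^\zeta\frac{(t-a)\,dt}{2\sqrt t\,\sqrt{t-b}\,\sqrt{t-\bar b}}
$$
in the upper half-plane cut along $b-\RR_+$. It is real for $\zeta>0$. For $\zeta<0$ it is purely imaginary, with $\im P<0$.

Let $\tau=\im\omega(b)$ and $\Sigma=\{\zeta:0<\im\omega<\tau\}$. The point $b$ divides the upper side of $\Sigma$ into a left part $l_-$ and a right part $l_+$. In the closure of $\Sigma$ put
$$
S(\zeta)=\int_0^\infty e^{-s}P(\zeta_s)\,ds,\qquad A=ie^{-\omega(b)}\bigl(S(b)-P(b)\bigr).
$$
Then $S-dS/d\omega=P$.

\begin{Lemma}
\label{lmCurve}
The numbers $a$ and $b$ can be chosen so that
\begin{itemize}
\item $P(b)$ is real, $S(0)=0$, $A>0$, $\pi/2<\tau<3\pi/2$, and $1\le\im b\le5$;
\item $\im P>0$ on $l_+$ and $\im P<0$ on $l_-$, the values being taken from $\Sigma$.
\end{itemize}
\end{Lemma}

{\noindent\bf Proof of the Lemma \ref{lmCurve}.} We first solve the equations $\im P(b)=0$ and $S(0)=0$.

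On the segment $[0,b]$ the argument of $dt/(\sqrt t\sqrt{t-b}\sqrt{t-\bar b})$ lies in $[\pi/4,\theta/2]$. After multiplication by $t$ it lies in $[\theta+\pi/4,3\theta/2]$. Hence $\im P(b)=0$ is equivalent to $a=r\hat a(\theta)$, where $\hat a$ is continuous and $\hat a(3\pi/4)<0$. Also
$$
\hat a(\pi/2)=\int_0^1\frac{s^{1/2}\,ds}{\sqrt{1-s^2}}\Big/\int_0^1\frac{s^{-1/2}\,ds}{\sqrt{1-s^2}}>\frac13,
$$
since $(1-s^2)^{-1/2}$ increases. Let $\theta_c\in(\pi/2,3\pi/4)$ be the first zero of $\hat a$.

Integration by parts gives $S(0)=\int_0^\infty e^{-\omega}dP$. So $S(0)=0$ means that $\hat a(\theta)$ is the mean value of $s$ with respect to the measure
$$
e^{-\omega(rs)}s^{-1/2}|s-e^{i\theta}|^{-1}ds,\quad s>0.
$$
This mean strictly decreases in $r$, because $\omega(r_2s)-\omega(r_1s)$ increases in $s$ for $r_2>r_1$. It tends to $+\infty$ as $r\to0$. If the decreasing factor $|s-e^{i\theta}|^{-1}$ is dropped, the mean becomes larger and equals $r^{-1}\rho/(2\rho-3)$.

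Therefore for $\pi/2\le\theta<\theta_c$ there is a unique solution $r(\theta)$. It is continuous, tends to $+\infty$ as $\theta\to\theta_c$, and
$$
0<a<\frac{\rho}{2\rho-3}\le\frac{40}{77}<\frac\pi6 .
$$
For $\theta=\pi/2$ we get $\tau\le r<3a<\pi/2$, while $\tau\to\rho\theta_c>3\pi/2$ as $\theta\to\theta_c$. Choose a segment $[\theta_1,\theta_2]$ at whose ends $\tau$ equals $\pi/2$ and $3\pi/2$, and inside which $\pi/2<\tau<3\pi/2$. There $1\le\im b\le5$, because $\im b=(\rho+\re b)\tan(\tau/\rho)$ and $-\im b\le\re b\le0$.

Next we find the signs of $\im P$ for all $\theta\in[\theta_1,\theta_2]$. On the ray $b+\RR_+$ we have
$$
\arg P'(t)=\arg(t-a)-\tfrac12\arg t-\tfrac12\arg(t-\bar b).
$$
For $\re t\le a$ this lies in $(0,\pi)$. For $X=\re t-a>0$ it lies in $(-\pi/2,\pi/2)$ and has the sign of
$$
\im\bigl[(t-a)^2\,\overline{t(t-\bar b)}\bigr]=v\bigl[(a'-X)(X^2+v^2)+2a(a'X+v^2)\bigr],
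$$
where $v=\im b$, $a'=a-\re b>0$. The function $(X-a')(X^2+v^2)/(a'X+v^2)$ increases for $X>a'$, so the sign changes exactly once. Thus $\im P$ first increases and then decreases along the ray. It vanishes at $b$. It also tends to zero at infinity, since $P$ is real on $\RR_+$ and $P'\to0$. Hence $\im P>0$ on this ray.

On the ray $t=bs$, $s>1$, we have $\arg dP=\arg(t-a)-\frac12\arg(t-\bar b)\in(0,\pi)$, so again $\im P>0$. Since $P=O(|\zeta|^{1/2})$, the Phragmén--Lindelöf principle gives $\im P>0$ in the angle between the two rays. This angle contains $l_+$.

Moving from $b$ along $l_-$ we have $\arg dt=\arg(t-b)=\tau/\rho-\pi$, and
$$
\arg dP=\tfrac12(\tau/\rho-\pi)+\bigl[\arg(t-a)-\tfrac12\arg t\bigr]-\tfrac12\arg(t-\bar b).
$$
Here $|t|\ge\rho\sin(\tau/\rho)>1>a$, so $\arg t<\arg(t-a)\le\arg(t-|t|)=(\pi+\arg t)/2$. The square bracket therefore lies in $(0,\pi/2]$. Also $\pi/2\le\arg(t-\bar b)<\pi$. Hence $\arg dP\in(-\pi,0)$, and $\im P<0$ on $l_-$.

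It remains to make $A$ positive. We have shown that $\im S(b)>0$, that is,
$$
\re(Ae^{i\tau})<0,\quad \theta\in[\theta_1,\theta_2].
$$
So $\im A>0$ at $\theta_1$ and $\im A<0$ at $\theta_2$. At some interior point $A$ is real, and then $A>0$ because $\cos\tau<0$.\qquad$\Box$
\bigskip

We fix these $a$, $b$ and put $\beta=-P(b)$. For $T>|\re\omega(b)|$ let
$$
\Pi=\{\zeta:\re\omega>-T,\ |\im\omega|<\tau\}.
$$
Denote by $J\in(-\rho,0)$ the real point of $\partial\Pi$, by $\gamma$ the bounded arc of $\partial\Pi$ from $\bar b$ to $b$, and by $\gamma_2$ the two remaining open rays. The indices $+$ and $-$ mark boundary values from above and below on the real axis, and from outside and inside $\Pi$ on $\gamma$. Let $\mathscr D=\CC\setminus(\gamma\cup[J,+\infty))$.

\begin{Lemma}
\label{lmPhase}
For large $T$ there is a function $G$, analytic in $\mathscr D$ and continuous up to each side of the cuts, with $G(\bar\zeta)=\overline{G(\zeta)}$ and the following properties. Put
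$$
h=G\pm i\beta+Ae^{\omega},\qquad h_0=G\pm2i\beta\qquad\mbox{for }\pm\im\zeta>0.
$$
\begin{enumerate}
\item $G=\nu\sqrt{-\zeta}+O(|\zeta|^{-1/2})$ as $\zeta\to\infty$.
\item $G_++G_-=0$ on $(0,+\infty)$, $G_+-G_-=-4i\beta$ on $(J,0)$, and $h_++h_-=0$ on $\gamma$.
\item $h/(\zeta-b)^{3/2}$, with the root cut along $\gamma$, is analytic and non-zero at $b$. The function $h_0/(-\zeta)^{3/2}$ is analytic and negative at $0$.
\item $\re h_-<0$ on $\gamma\setminus\{b,\bar b\}$, $\re h<0<\re G$ on $\gamma_2$, and $\re G<0$ on $[J,0)$, the values being taken from $\Pi$.
\item There is a simple arc $\gamma_1$ in $\Pi$ from $\bar b$ to $b$, meeting $\RR$ at one point $J_1\in(J,0)$, on which $\re h>0$ except at the ends. There is a pair $\gamma_3$ of conjugate curves, which start at $0$ at the angles $\pm\pi/3$, do not return to $\RR$, avoid $\gamma\cup\gamma_1$ and end with vertical rays in the right half-plane, such that $\re G>0$ on $\gamma_3\setminus\{0\}$. All these curves are piecewise smooth.
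\end{enumerate}
\end{Lemma}

{\noindent\bf Proof of the Lemma \ref{lmPhase}.} In $\Sigma$ put $H=-i(S+\beta)+Ae^\omega$. Then $H(b)=0$ and $H-dH/d\omega=-i(P-P(b))$. Hence $H$ is $(\zeta-b)^{3/2}$ times a function analytic and non-zero at $b$. In the same way $S(0)=0$ shows that $S/\zeta^{3/2}$ is analytic at $0$, with the value $2a/(3r)$, and that $S$ is purely imaginary on $(-\rho,0)$, with $\im S<0$.

Along each line $\im\omega=\mathrm{const}$ we have
\begin{equation}
\label{eqMono}
\frac{\partial}{\partial\re\omega}\bigl(e^{-\re\omega}\re H\bigr)=-e^{-\re\omega}\im P.
\end{equation}
By Lemma \ref{lmCurve}, $\re H<0$ on $l_-$ and $l_+$, and $\im S>0$ on $l_+$. As $\re\omega\to-\infty$, the function $\re H$ tends to $\im P(-\rho)\in[-\infty,0)$ uniformly in $\Sigma$. We choose $T$ so that $\re H<0$ for $\re\omega\le-T$.

In $\Pi\cap\Sigma$ put $G=-i(S+2\beta)$, so that $h=H$ there. Continue $G$ and $P$ through $l_+$ to the upper half-plane cut along $\gamma$, and call the continuation of the latter $\tilde P$. A circuit around $b$ changes the signs of $H$ and of $P+\beta$. Therefore $h_++h_-=0$ on $\gamma$, and
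\begin{equation}
\label{eqLeft}
G=iS-2Ae^\omega,\qquad \tilde P+2\beta=-P\qquad\mbox{in }\Sigma\setminus\overline\Pi.
\end{equation}
So $G$ is real on $(-\rho,J)$, and $\tilde P+2\beta$ is purely imaginary on $(-\infty,J)$. Since $\tilde P$ is real on $\RR_+$, the expansion of $\tilde P+2\beta$ at infinity has no constant term:
$$
\tilde P+2\beta=\sqrt\zeta+O(|\zeta|^{-1/2}).
$$
Whenever the ray $\{\zeta_s\}_{s\ge0}$ avoids $\gamma$,
\begin{equation}
\label{eqG}
G(\zeta)=-i\int_0^\infty e^{-s}\bigl(\tilde P(\zeta_s)+2\beta\bigr)\,ds.
\end{equation}

For finite $\rho$, formula \eqref{eqG} shows that $G$ is real on $(-\infty,-\rho)$ as well. By \eqref{eqLeft} and \eqref{eqG} it is bounded near $-\rho$. So in all cases reflection extends $G$ analytically to $\mathscr D$. Statement 1 follows from \eqref{eqG}, as $\int_0^\infty e^{-s+s/(2\rho)}ds=\nu$. In the left half-strip for $\rho=\infty$ one integrates only up to $\gamma$, and the boundary term is exponentially small. Statements 2--4 are now immediate.

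To find $\gamma_1$, consider the rectangle $-T<\re\omega<T'$, $0<\im\omega<\tau$, with large $T'$. On its left and upper sides $\re H\le0$. On the lower side $\re H=Ae^\omega>0$ for $\omega\ge0$, and by \eqref{eqMono} the set where $\re H>0$ is an interval. On the right side $\re H=Ae^{T'}(\cos\im\omega+o(1))$, and this relation may be differentiated. Since $\tau<3\pi/2$, the part of the boundary where $\re H>0$ is a single arc, with $\omega=0$ in its interior.

Near $b$ the argument of $H$ varies by nearly $3\pi/2$ within the rectangle, so $\re H>0$ in a small sector with vertex $b$. By the maximum principle, the component of $\{\re H>0\}$ containing this sector reaches the boundary arc just found. We go from $b$ through this component and then along that arc to a point of $(J,0)$. Together with the conjugate path this gives $\gamma_1$.

Finally, for $\zeta>0$ we have
$$
dS/d\omega=e^\omega\int_\zeta^\infty e^{-\omega}dP>0,
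$$
since the integral over $\RR_+$ vanishes and $P'$ changes sign once, from minus to plus. Thus $\re G=\im S>0$ just above the positive axis, and also for small $\zeta$ with $0<\arg\zeta\le\pi/3$. The function $iG$ continues analytically across the positive axis. By statement 1 its derivative is $(\nu+o(1))/(2\sqrt\zeta)$ for large $\re\zeta$, so $\re G$ increases upwards along the vertical rays situated there. This gives $\gamma_3$.\qquad$\Box$
\bigskip

We turn to the spectral data. In the $\lambda$-plane put
$$
\begin{array}{lll}
E=\exp(2Ae^\lambda),&\mathscr P=\{\re\lambda>2,\ |\im\lambda|<\tau\},&\rho=\infty,\\[1mm]
E=\exp\bigl(2A\lambda^\rho/(\nu\sqrt\rho)\bigr),&\mathscr P=\{|\lambda|>2,\ |\arg\lambda|<\tau/\rho\},&\rho<\infty.
\end{array}
$$
Since $\cos\tau<0$, the function $E$ decays on $\partial\mathscr P$ faster than any exponential.

Let $\mathscr B$ be the Banach space of functions $u_1$ analytic for $\re\lambda>0$, with the norm $\sup|\lambda u_1(\lambda)|$. For $u_1\in\mathscr B$ put
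$$
w=2i\sqrt\lambda,\qquad u(\lambda)=\frac1{2\pi i}\int_1^\infty\frac{dt}{E(t)(t-\lambda)}+u_1(\lambda),\qquad g=wE\,(1+u).
$$
Then $u=O(1/\lambda)$ at infinity, uniformly up to the cut, and
\begin{equation}
\label{eqKirch}
g_+-g_-=w\quad\mbox{on }(1,+\infty).
\end{equation}
We also write $\varphi_0(x,\lambda)=\sin(x\sqrt\lambda)/\sqrt\lambda$. For solutions of differential equations the prime means $d/dx$, and $W(y_1,y_2)=y_1y_2'-y_1'y_2$.

\begin{Lemma}
\label{lmGL}
There exist $u_1\in\mathscr B$, a real-analytic potential $q$ on $\RR_+$ and an entire function $m$ with the following properties. Let $\varphi,\psi$ solve \eqref{eqMain} with
$$
\varphi(0)=0,\quad\varphi'(0)=1,\qquad \psi(0)=1,\quad\psi'(0)=m(\lambda).
$$
Put $\tilde\psi=\psi+g\varphi$ in $\mathscr P$ and $\tilde\psi=\psi$ outside $\mathscr P$. Then for each fixed $x>0$
\begin{equation}
\label{eqInf}
\varphi=(1+a_1)\varphi_0+a_2\varphi_0',\qquad
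\tilde\psi=\bigl(1+a_1-a_2\sqrt{-\lambda}\bigr)e^{-x\sqrt{-\lambda}},
\end{equation}
where $a_{1,2}=O(1/\lambda)$ as $\lambda\to\infty$, uniformly in $\arg\lambda$. For every real $\lambda_*$, as $\lambda\to-\infty$,
\begin{equation}
\label{eqDiag}
2\sqrt{\lambda_*-\lambda}\;\varphi\psi=1+\frac{q-\lambda_*}{2(\lambda-\lambda_*)}+\frac{3(q-\lambda_*)^2-q''}{8(\lambda-\lambda_*)^2}+O(\lambda^{-3}).
\end{equation}
\end{Lemma}

{\noindent\bf Proof of the Lemma \ref{lmGL}.} Let $d\varrho$ be the complex measure equal to $-\pi^{-1}\sqrt t\,dt$ on $[0,2]$ and to $g(t)\,dt/(2\pi i)$ on the positively oriented contour $\partial\mathscr P$. Put
$$
\tilde m(\lambda)=-\sqrt{-\lambda}+\int\frac{d\varrho(t)}{t-\lambda},
$$
and let $m=\tilde m-g$ in $\mathscr P$, $m=\tilde m$ outside. The jump of $-\sqrt{-\lambda}$ on the positive axis is $w$. By the Sokhotski formulas and \eqref{eqKirch}, $m$ has no jumps. At the nodes of the contour it grows at most logarithmically, so it is entire.

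Consider the Gelfand--Levitan equation
\begin{equation}
\label{eqGL}
\begin{gathered}
K(x,y)+F(x,y)+\int_0^xK(x,\xi)F(\xi,y)\,d\xi=0,\\
F(x,y)=\int\varphi_0(x,t)\varphi_0(y,t)\,d\varrho(t).
\end{gathered}
\end{equation}
The kernel $F$ is entire in $x,y$ and affine in $u_1$. Let $F_x$ be the operator with this kernel in $L_2(0,x)$. The Fredholm determinant $\Delta(x,u_1)=\det(I+F_x)$ is entire in both arguments, and $\Delta(0,u_1)=1$. We must choose $u_1$ so that $\Delta\ne0$ for all $x\ge0$.

First we show that $\Delta(x,\cdot)\not\equiv0$ for each $x>0$. Take $u_1$ for which $\dim\ker(I+F_x)$ is minimal, and let $f$ belong to this kernel. A variation $u_1+s\dot u$ changes $F_x$ to $F_x+s\dot F$. The dimension cannot drop, so $\dot Ff$ lies in the range of $I+F_x$. As $F$ is symmetric, $\int_0^xf\,\dot Ff\,d\xi=0$.

For $\dot u(t)=1/(t-\lambda)$, $\lambda<0$, this reads
$$
\frac1{2\pi i}\int_{\partial\mathscr P}\frac{\hat f(t)^2w(t)E(t)}{t-\lambda}\,dt=0,\qquad \hat f(t)=\int_0^xf(\xi)\varphi_0(\xi,t)\,d\xi .
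$$
So this Cauchy integral vanishes outside $\mathscr P$ and equals $\hat f^2wE$ inside. It is bounded on $[3,+\infty)$, whence $\hat f^2=O(1/E)$ there. The sine transform of the compactly supported function $f$ thus decays faster than any exponential, and $f=0$.

The function $\Delta(\cdot,0)$ has at most countably many zeros $x_j>0$. By Baire's theorem there is $u_*\in\mathscr B$ with $\Delta(x_j,u_*)\ne0$ for all $j$. Then $s\mapsto\Delta(x,su_*)$ does not vanish identically for any $x\ge0$. By the Weierstrass preparation theorem and Puiseux expansions, its zeros form locally finitely many branches $s(x)$. As $x$ runs over $\RR_+$, they cover a set of zero area. We take $u_1=su_*$ with $s$ outside this set.

Now \eqref{eqGL} has a unique solution for every $x\ge0$, and it is real-analytic. Put $q=2\frac{d}{dx}K(x,x)$. Apply $\partial_x^2-\partial_y^2-q$ to \eqref{eqGL} and integrate by parts, using $F_{xx}=F_{yy}$ and $F(0,y)=K(x,0)=0$. As in \cite{Marchenko,FY}, we find that $K_{xx}-K_{yy}-qK$ solves the homogeneous equation and hence vanishes. Therefore
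$$
\varphi=\varphi_0+\int_0^xK(x,y)\varphi_0(y,\lambda)\,dy,\qquad K(x,y)=-\int\varphi(x,t)\varphi_0(y,t)\,d\varrho(t).
$$

Following the method of spectral mappings \cite{FY}, for any solution of $-y''=\lambda y$ put
$$
\mathscr Ty=y-\int\varphi(x,t)\,\frac{W(y,\varphi_0(\cdot,t))}{\lambda-t}\,d\varrho(t)=(1+a_1)y+a_2y'.
$$
The $x$-derivative of the fraction is $y\varphi_0$, and $q=-2\int(\varphi\varphi_0)'d\varrho$. Two differentiations now show that $\mathscr Ty$ solves \eqref{eqMain}. The initial data of $\mathscr T\varphi_0$ are $(0,1)$, and those of $\mathscr Te^{-x\sqrt{-\lambda}}$ are $(1,\tilde m)$. This gives \eqref{eqInf}. The coefficients $a_{1,2}$ are Cauchy integrals of densities that decay rapidly together with their derivatives, so they are $O(1/\lambda)$ uniformly up to the contour.

On the negative axis $a_{1,2}$ have expansions in powers of $1/\lambda$ which may be differentiated in $x$. For $R=\varphi\psi$ we have $2\sqrt{-\lambda}R=(1+a_1)^2+\lambda a_2^2$ up to an exponentially small term. So the left side of \eqref{eqDiag} has an expansion starting with $1$. Its coefficients are found from the identity $4(q-\lambda)R^2=1+2RR''-R'^2$.\qquad$\Box$
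\bigskip

The last Lemma describes the elliptic model. In the simply connected domain $\mathscr D$ put
$$
Y=\bigl(-\zeta(\zeta-b)(\zeta-\bar b)\bigr)^{-1/4},\qquad z(\zeta)=\frac12\int_{-\infty}^\zeta Y^2\,dt,\qquad \Omega=2z(b),
$$
with the branch positive on $(-\infty,J)$. The cycles around two disjoint paths from $\infty$ to $b$ and to $\bar b$ form a basis of cycles, so $\Omega,\bar\Omega$ generate the period lattice. Let $\wp$ and $\sigma$ be its Weierstrass functions. Then $z\sim(-\zeta)^{-1/2}$ at infinity, and
$$
\wp(z)=-\zeta+\tfrac23\re b,\qquad \wp'(z)=-2Y^{-2}.
$$

For real $c$ and $n$ put $\kappa=e^{c-2in\beta}$. Let $\kappa_\zeta$ equal $\kappa$ on the upper half of $\gamma$ and $\bar\kappa$ on the lower half. Consider the following relations for a row $(t_1,t_2)$:
\begin{equation}
\label{eqModel}
(t_1,t_2)_+=\begin{cases}
(it_2,\ it_1)_-&\mbox{on }(0,+\infty),\\
(e^{4in\beta}t_1,\ e^{-4in\beta}t_2)_-&\mbox{on }(J,0),\\
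(-i\kappa_\zeta^{-1}t_2,\ -i\kappa_\zeta t_1)_-&\mbox{on }\gamma.
\end{cases}
\end{equation}

\begin{Lemma}
\label{lmModel}
There are $k\in\CC$ and a choice of sign in
\begin{equation}
\label{eqd}
\pm d=\frac{\bar\Omega}2+\frac{c\im\Omega+2n\beta\re\Omega}{\pi}
\end{equation}
such that both rows of the matrix
$$
N=Y\begin{pmatrix}f(z)&-f(-z)\\ f'(z)&-f'(-z)\end{pmatrix},\qquad f(z)=\frac{\sigma(z+d)}{\sigma(z)\sigma(d)}e^{kz},
$$
satisfy \eqref{eqModel}. Moreover, $\det N=2$. Outside any neighborhoods of $0,b,\bar b$ we have $N=O(1+|\zeta|^{1/4})$, uniformly for all $n$ and bounded $c$.
\end{Lemma}

{\noindent\bf Proof of the Lemma \ref{lmModel}.} The function $f$ has the form used by Hermite for the Lamé equation. We require
\begin{equation}
\label{eqMult}
f(z-\Omega)=-\kappa f(z),\qquad f(z-\bar\Omega)=\bar\kappa f(z).
\end{equation}
If $\eta_1,\eta_2$ are the quasi-periods belonging to $\Omega,\bar\Omega$, it suffices to solve
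$$
\eta_1d+k\Omega=i\pi-c+2in\beta,\qquad \eta_2d+k\bar\Omega=-c-2in\beta.
$$
Legendre's relation $\eta_1\bar\Omega-\eta_2\Omega=\pm2\pi i$ gives \eqref{eqd}. The imaginary parts of the lattice points are multiples of $\im\Omega$. Hence {\it the distance from $d$ to the lattice is at least} $|\im\Omega|/2$.

So $f$ is well defined and has the residue $1$ at zero. It depends only on $\kappa$, which ranges over a compact set, and the uniform bound follows. The classical identity
\begin{equation}
\label{eqff}
f(z)f(-z)=\wp(d)-\wp(z)
\end{equation}
gives $\det N=-Y^2\wp'(z)=2$.

On $(0,+\infty)$ we have $Y_+=-iY_-$, $z_+=-z_-$. On the upper half of $\gamma$ we have $Y_+=-iY_-$, $z_+=\Omega-z_-$, and on the lower half $Y_+=iY_-$, $z_+=\bar\Omega-z_-$. On $(J,0)$ we have $Y_+=-Y_-$, $z_+=z_-+\Omega-\bar\Omega$. Together with \eqref{eqMult} this gives \eqref{eqModel}.\qquad$\Box$

\section{Proofs of the Theorems}

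{\noindent\bf Proof of the Theorems \ref{thLog} and \ref{thPower}.} Let $q$ be the potential of Lemma \ref{lmGL}. The number $\rho$ and all contours of Lemma \ref{lmPhase} are fixed, $x$ is large, and $o(1)$ refers to $x\to+\infty$.

\bigskip
{\bf\noindent Step 1}. Scaling and normalization.

Put $\lambda=\mu^2(\ell+\zeta)$ and $n=x\mu/\nu$, where
$$
\mu=1,\quad \ell=\log x\quad(\rho=\infty),\qquad\qquad \mu=\sqrt{x^\alpha/\rho},\quad\ell=\rho\quad(\rho<\infty).
$$
Then $n\to+\infty$, $E=\exp(2nAe^\omega)$ and $w=2i\mu\sqrt{\ell+\zeta}$. The image of $\Pi$ lies in $\mathscr P$ and differs from it by a bounded set. Uniformly near $\overline\Pi$ we have $u=o(1)$, so $g\ne0$ there.

The factor $\sqrt{\ell+\zeta}$ is removed by a Szegő function. Put
\begin{gather*}
\mathfrak l(\zeta)=\log\frac{\sqrt{\ell+\zeta}}{\sqrt\ell+\sqrt{-\zeta}},\qquad
c=\int_\gamma\mathfrak l\,Y_+^2\,dt\Big/\int_\gamma Y_+^2\,dt,\\
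D(\zeta)=\bigl(\sqrt\ell+\sqrt{-\zeta}\bigr)^{1/2}\exp\Bigl(\frac{1}{2\pi iY^2(\zeta)}\int_\gamma\frac{(\mathfrak l(t)-c)Y_+^2(t)}{t-\zeta}\,dt\Bigr).
\end{gather*}
The denominator in $c$ is $\Omega-\bar\Omega\ne0$, and $c$ is real by symmetry. For finite $\rho$ these objects do not depend on $x$. For $\rho=\infty$ we have $\mathfrak l=o(1)$ near $\gamma$ and $c=o(1)$.

By the choice of $c$, the exponent in $D$ is $O(|\zeta|^{-1/2})$ at infinity. It is bounded in the whole plane, uniformly in $x$. The Sokhotski formulas give
$$
D_+D_-=\sqrt{\ell+\zeta}\ \mbox{ on }(0,+\infty),\qquad D_+D_-=e^{-c}\sqrt{\ell+\zeta}\ \mbox{ on }\gamma,
$$
and $D$ has no other jumps. The quotient $w/(\mu D^2)$ and its inverse are bounded on all our contours and near $0,b,\bar b$, uniformly in $x$.

The arc $\gamma_1$ divides $\Pi$ into a bounded part $\Pi_1$ and an unbounded part $\Pi_2$. Let $\Lambda^+$ and $\Lambda^-$ be the upper and lower regions between $\gamma_3$ and the positive axis. Define
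$$
y_2=\begin{cases}\psi+g\varphi&\mbox{in }\Pi,\\ \psi&\mbox{outside }\Pi,\end{cases}
\qquad
y_1=\begin{cases}\varphi-y_2/g&\mbox{in }\Pi_1,\\ \varphi\mp y_2/w&\mbox{in }\Lambda^\pm,\\ \varphi&\mbox{elsewhere},\end{cases}
$$
and consider, as a function of $\zeta$, the row
$$
\mathbf t=(t_1,t_2)=\bigl(2\mu De^{-nG}y_1,\ D^{-1}e^{nG}y_2\bigr).
$$
It is piecewise analytic and locally bounded.

For large $|\zeta|$ we have $y_2=\tilde\psi$. In $\Lambda^\pm$,
$$
\varphi_0\mp e^{-x\sqrt{-\lambda}}/w=e^{x\sqrt{-\lambda}}/(2\sqrt{-\lambda}),
$$
and outside $\Lambda^\pm$ the function $\varphi_0$ equals the same expression up to an exponentially small term. So \eqref{eqInf} and statement 1 of Lemma \ref{lmPhase} give, for fixed $x$,
\begin{equation}
\label{eqNorm}
\mathbf t=(-\zeta)^{-1/4}\bigl((1,1)+O(|\zeta|^{-1/2})\bigr),\quad\zeta\to\infty.
\end{equation}

\bigskip
{\bf\noindent Step 2}. The jumps of $\mathbf t$.

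We use \eqref{eqKirch}, statement 2 of Lemma \ref{lmPhase} and the jumps of $D$.
\begin{itemize}
\item On $(0,+\infty)$ we have $(y_1,y_2)_+=(-y_2/w,\ wy_1)_-$. This is exactly the first relation \eqref{eqModel} for $\mathbf t$.

\item On $(J_1,0)$ we have $(y_1,y_2)_+=(y_1,\ y_2+wy_1)_-$. On $(J,J_1)$, where $y_1=-\psi/g$, we have
$$
y_{1+}=(g_-/g_+)y_{1-},\qquad y_{2+}=(g_+/g_-)y_{2-}+wy_{1-},
$$
with $g_+/g_-=1+o(1)$. On both intervals the jump matrix of $\mathbf t$ differs from that in \eqref{eqModel} by $o(1)+O(e^{2n\re G})$.

\item On $\gamma$ we have $(y_1,y_2)_+=(y_1+y_2/g,\ -gy_1)_-$. Since
$$
\frac{g\,e^{n(G_++G_-)}}{2\mu D_+D_-}=i(1+u)\kappa_\zeta,
$$
this becomes
$$
t_{1+}=\frac{D_+}{D_-}e^{2nh_-}t_{1-}-\frac{i\,t_{2-}}{(1+u)\kappa_\zeta},\qquad t_{2+}=-i(1+u)\kappa_\zeta\,t_{1-}.
$$

\item On $\gamma_1$ and $\gamma_3$ the jump matrices are $I+O(e^{-2n\re h})$ and $I+O(e^{-2n\re G})$ respectively.

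\item On $\gamma_2$ the jump matrix is $I+O(e^{2n\re h})$. Inside $\Lambda^\pm$ it is conjugated by a triangular matrix $I+O(e^{-2n\re G})$. This does not affect the estimate, as $\re G>0$ on $\gamma_2$.
\end{itemize}

Fix small disjoint discs around $0,b,\bar b$. By statements 4 and 5 of Lemma \ref{lmPhase}, all the exponential error terms above tend to zero uniformly outside these discs. On the unbounded parts of $\gamma_2$ and $\gamma_3$ they are $O(\exp(-\varepsilon n|\zeta|^{1/2}))$ for some $\varepsilon>0$.

\bigskip
{\bf\noindent Step 3}. Local solutions.

We use the Airy construction of \cite{DKMVZ,Deift}. Write $[s]=\diag(s,s^{-1})$. In the disc around $b$ put
$$
\delta=\frac{g^{1/2}e^{n(G-h)}}{\sqrt{2\mu}\,D},\qquad \delta_0=\frac{\delta}{\sqrt{1+u}},\qquad U=(g^{1/2}y_1,\ g^{-1/2}y_2),
$$
with any analytic branch of $g^{1/2}$. The functions $\delta^{\pm1}$ are uniformly bounded, and $\mathbf t=\sqrt{2\mu}\,U[\delta e^{nh}]^{-1}$. With $v_0=g^{1/2}\varphi$ and $v_1=g^{-1/2}\psi$, the row $U$ equals
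\begin{equation}
\label{eqThree}
(v_0,\ v_1),\qquad(v_0,\ v_0+v_1),\qquad(-v_1,\ v_0+v_1)
\end{equation}
outside $\Pi$, in $\Pi_2$ and in $\Pi_1$ respectively.

By statements 3--5 of Lemma \ref{lmPhase} there is a conformal coordinate $\xi$ with $h=-\frac23\xi^{3/2}$ in which $\gamma_2$, $\gamma$, $\gamma_1$ lie in the open sectors of opening $2\pi/3$ around the directions $0$, $2\pi/3$, $-2\pi/3$. Powers of $\xi$ are cut along $\gamma$.

The functions $A_j(\xi)=e^{2\pi ij/3}\Ai(e^{2\pi ij/3}\xi)$, $j=0,\pm1$, have zero sum. Let $\mathscr A(\xi)$ be the matrix whose first row is \eqref{eqThree} with $v_0,v_1$ replaced by $A_0,A_{-1}$, and whose second row is the derivative of the first. The asymptotics of $\Ai$ in $|\arg\xi|<\pi$ give, on the whole boundary of the disc,
\begin{gather*}
\mathscr A(n^{2/3}\xi)=\mathscr A_0(n^{2/3}\xi)\bigl(I+O(1/n)\bigr)[e^{nh}],\\
\mathscr A_0(\xi)=\frac{[\xi^{-1/4}]}{2\sqrt\pi}\begin{pmatrix}1&-i\\-1&-i\end{pmatrix}.
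\end{gather*}
Here the case in \eqref{eqThree} is selected by the position of $\zeta$.

Let $N$ be the matrix of Lemma \ref{lmModel} with our $c$ and $n$. Put
$$
N^{loc}=\bigl\{N[\delta_0]\,\mathscr A_0(n^{2/3}\xi)^{-1}\bigr\}\,\mathscr A(n^{2/3}\xi)\,[\delta e^{nh}]^{-1}.
$$
The rows of $N[\delta_0]$ and of $\mathscr A_0$ have the same jump $(p_1,p_2)_+=(p_2,-p_1)_-$ on $\gamma$. The factor in braces is therefore single-valued. It is $O(|\xi|^{-1/2})$, hence analytic. So $N^{loc}$ is bounded, has a constant non-zero determinant, and has the same jumps as $\mathbf t$ in the disc. On the boundary $N^{loc}=(I+o(1))N$.

Near $\bar b$ the picture is reflected. There we use $A_1$ in place of $A_{-1}$, and $i$ in place of $-i$ in $\mathscr A_0$.

Near $0$ we replace $g$ and $h$ by $w$ and $h_0$ in the definitions of $\delta$, $U$, $\xi$ and $N^{loc}$, and take $\delta_0=\delta$. Now $\xi>0$ for $\zeta<0$, and the cut is the positive $\zeta$-axis. Let $v_0=w^{1/2}\varphi$, and let $v_1$ be the continuation of $w^{-1/2}y_2$ from the lower half-plane. By \eqref{eqKirch}, $U$ takes the values \eqref{eqThree} in the lower half-disc outside $\Lambda^-$, in the upper half-disc outside $\Lambda^+$, and in $\Lambda^+$. In $\Lambda^-$ it equals $(v_0+v_1,v_1)$. The same substitution of Airy functions gives the same $\mathscr A_0$, and a matrix $N^{loc}$ with the same properties.

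\bigskip
{\bf\noindent Step 4}. Asymptotics of the potential.

Let $\mathbf r=(r_1,r_2)$ be equal to $\mathbf t(N^{loc})^{-1}$ in the discs and to $\mathbf tN^{-1}$ outside them. Outside the discs
$$
r_1=-\tfrac12Y\bigl(t_1f'(-z)+t_2f'(z)\bigr),\qquad r_2=\tfrac12Y\bigl(t_1f(-z)+t_2f(z)\bigr).
$$
Since $f(z)=1/z+O(1)$, formula \eqref{eqNorm} shows that $\mathbf r\to(1,0)$ as $\zeta\to\infty$.

For fixed $x$ the row $\mathbf r$ is bounded. It is analytic off a piecewise smooth contour $\Gamma$ independent of $x$, which consists of the three circles and of the parts of $\gamma,\gamma_1,\gamma_2,\gamma_3,[J,0]$ outside the discs. Orient $\Gamma$ in any way, with the side $+$ on the left. By Steps 2 and 3, $\mathbf r_+=\mathbf r_-(I+V)$, where
$$
\sup_\Gamma\,(1+|\zeta|)^j|V(\zeta)|=o(1)\quad\mbox{for every }j.
$$
Liouville's theorem gives
$$
\mathbf r(\zeta)=(1,0)+\frac1{2\pi i}\int_\Gamma\frac{\mathbf r_-(t)V(t)}{t-\zeta}\,dt .
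$$
The Cauchy operator is bounded in $L_2(\Gamma)$, so $\|\mathbf r_--(1,0)\|_{L_2(\Gamma)}=o(1)$.

Fix $J'\in(-\rho,J)$. Expanding the Cauchy kernel, we obtain for real $\zeta\le J'$
$$
\mathbf r=(1,0)+o(1)\zeta^{-1}+o(1)\zeta^{-2},
$$
where the first $o(1)$ does not depend on $\zeta$ and the second is uniform in $\zeta$. On this ray
$$
2\mu\varphi\psi=t_1t_2=-Y^2\bigl(r_1f(z)+r_2f'(z)\bigr)\bigl(r_1f(-z)+r_2f'(-z)\bigr).
$$

The functions $f(z)f'(-z)+f'(z)f(-z)$ and $f'(z)f'(-z)$ are even and elliptic, with poles only at the lattice points, of orders at most $2$ and $4$. So they are polynomials in $\zeta$ of degrees at most $1$ and $2$, with bounded coefficients. Using \eqref{eqff}, we get
\begin{equation}
\label{eqProd}
2\mu\sqrt{-\zeta}\,\varphi\psi=\frac{-\zeta+\frac23\re b-\wp(d)}{|\zeta-b|}+o(1)\zeta^{-1}+o(1)\zeta^{-2},\quad\zeta\le J',
\end{equation}
with the same meaning of the two symbols $o(1)$.

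By Lemma \ref{lmCurve}, $b$ lies in a compact subset of the upper half-plane that is independent of $\rho$. The point $d$ stays at a distance at least $|\im\Omega|/2$ from the lattice. Hence $\wp(d)$ is bounded by an absolute constant. Comparison of \eqref{eqProd} with \eqref{eqDiag} for $\lambda_*=\mu^2\ell$ now gives
\begin{equation}
\label{eqq}
q(x)=\mu^2\bigl(\ell+2\wp(d)+\tfrac23\re b+o(1)\bigr),\qquad |q''(x)|\le C\mu^4
\end{equation}
for large $x$, with an absolute constant $C$. On $[x,x+1/\mu]$ the quantities $\mu^2\ell$ and $\mu^2$ change by $o(\mu^2)$. Taylor's formula on this segment gives $|q'(x)|\le C\mu^3$, again with an absolute constant.

For $\rho=\infty$ we have $n=x$ and $c=o(1)$. So $q=\log x+Q(x)+o(1)$, where
$$
Q(x)=2\wp\Bigl(\frac{\bar\Omega}2+\frac{2\beta\re\Omega}{\pi}\,x\Bigr)+\frac23\re b .
$$
This function is periodic, since $\Omega+\bar\Omega$ is a real period of $\wp$.

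For finite $\rho$ we have $1/\rho<\alpha$, and \eqref{eqq} gives $|x^{-\alpha}q-1|\le C\alpha$ for large $x$, with an absolute $C$. From now on $\rho$ exceeds a sufficiently large absolute constant. Then in both cases $\re q\to+\infty$ and \eqref{eqTum} holds.

\bigskip
{\bf\noindent Step 5}. Absence of the spectrum.

Fix a real $\lambda<\min(0,\inf\re q-1)$. For large $x$ the point $\zeta=\lambda/\mu^2-\ell$ lies to the left of $J'$. By \eqref{eqProd}, the product $\varphi(x,\lambda)\psi(x,\lambda)$ is bounded in $x$. On the other hand,
$$
(|\varphi|^2)''=2|\varphi'|^2+2(\re q-\lambda)|\varphi|^2\ge2|\varphi|^2,\qquad\varphi(0)=0,
$$
so $|\varphi|$ grows at least exponentially. Hence $\psi(\cdot,\lambda)\in L_2(\RR_+)$.

By \eqref{eqTum} the resolvent is compact and the entire Weyl solution $\eta$ exists. For the values of $\lambda$ just considered, $\eta$ is proportional to $\psi$, so
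$$
\eta'(0,\lambda)=m(\lambda)\,\eta(0,\lambda).
$$
All three functions are entire, so this holds in $\CC$. At a zero of $\eta(0,\lambda)$ the solution $\eta$ would be trivial. Therefore there are no such zeros, and the spectrum is empty.

This proves Theorem \ref{thLog}. For Theorem \ref{thPower} we add a large positive constant to $q$. The inequalities for $\re q$ and $\arg q$ then hold on all of $\RR_+$, and the spectrum remains empty.\qquad$\Box$

\bigskip
{\noindent\bf Proof of the Corollary.} Starting from Theorem \ref{thLog}, we insert the eigenvalues one at a time by double commutation \cite{GT}. Let $q=\log(1+x)+O(1)$. Such operators are bounded perturbations of a self-adjoint operator with compact resolvent, so their spectra consist of eigenvalues.

Put $k=\sqrt{\log x}$ and fix $\lambda$. For large $C$ and $x$, the region $|p-k|\le C/k$ is forward invariant for the Riccati equation $p'=q-\lambda-p^2$. So \eqref{eqMain} has a solution with $y'/y=k+O(1/k)$. The solution $\eta=y\int_x^\infty y^{-2}$ and its derivative decay faster than any exponential. Every solution not proportional to $\eta$ therefore also satisfies $y'/y=k+O(1/k)$.

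Let $\lambda_1$ lie outside the spectrum, and let $\varphi_1=\varphi(\cdot,\lambda_1)$. Choose $s\in\CC$ so that $\Theta=s+\int_0^x\varphi_1^2$ has no zeros on $\RR_+$. For large $x$ the function $v=\Theta/\varphi_1^2$ satisfies $v'=1-2v\varphi_1'/\varphi_1$. Hence $v=1/(2k)+O(k^{-3})$ and $v'=O(k^{-2})$. It follows that
$$
\tilde q=q-2(\log\Theta)''=q+2v'/v^2=q+O(1).
$$

The function $\varphi_1/\Theta$ is an eigenfunction of $L_{\tilde q}$ with the eigenvalue $\lambda_1$. For $\lambda\ne\lambda_1$, the function
$$
\tilde\eta=\eta-\frac{\varphi_1W(\eta,\varphi_1)}{(\lambda-\lambda_1)\Theta}
$$
is a square-integrable solution of the new equation. We have $\tilde\eta(0)=\eta(0)$, and $\tilde\eta'(0)=\eta'(0)$ when $\eta(0)=0$. So $\tilde\eta$ is non-trivial, and the spectrum has gained exactly the point $\lambda_1$.\qquad$\Box$

\bigskip
{\noindent\bf Proof of the Theorem \ref{thPos}.} We may assume that $\re q\ge0$ and $M>0$. Choose $0<t<\pi/(2M)$ with $e^{-t\re q}\in L_1(\RR_+)$. By the Golden--Thompson inequality \cite{Simon}, $\exp(-tL_{\re q})$ is of trace class. In particular, $L_q$ has compact resolvent.

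The Trotter formula gives $|\exp(-sL_q^*)f|\le\exp(-sL_{\re q})|f|$. Hence $\exp(-tL_q^*/2)$ is a Hilbert--Schmidt operator, and $\exp(-tL_q^*)$ is of trace class.

Let $\mathscr M$ be the orthogonal complement of the root functions of $L_q$. It is invariant under the resolvent and the semigroup of $L_q^*$, and the part $B$ of $L_q^*$ in $\mathscr M$ has an entire resolvent. By the spectral mapping theorem for eigenvalues, the trace class operator $e^{-tB}$ has no non-zero eigenvalues. Therefore \cite[Ch.~V, \S5]{GK}
$$
\|(I-ze^{-tB})^{-1}\|\le\exp\bigl(|z|\,\|e^{-tB}\|_1\bigr).
$$
The identity
$$
(B-\lambda)^{-1}=\bigl(I-e^{t\lambda}e^{-tB}\bigr)^{-1}\int_0^te^{s(\lambda-B)}ds
$$
gives $\|(B-\lambda)^{-1}\|\le\exp(Ce^{t\re\lambda})$ for $\re\lambda\ge-1$.

Outside the half-strip $\re\lambda\ge0$, $|\im\lambda|\le M$, the norm of the resolvent is at most the inverse distance to this half-strip. We apply the Phragmén--Lindelöf theorem in a larger half-strip whose width is between $2M$ and $\pi/t$. It shows that $(B-\lambda)^{-1}$ is bounded in $\CC$. This function tends to zero as $\lambda\to-\infty$, so it vanishes, and $\mathscr M=\{0\}$.\qquad$\Box$

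\end{document}
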